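\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\rad}{rad}

\title{Rapid decay for groups and their stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated group acting on a complete CAT(0) space of
finite Nagata dimension has the rapid decay property if and only if its
approximate point stabilizers have the property uniformly, for the induced
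length. The action need not be proper or cocompact, and the stabilizers are
otherwise arbitrary. We also give necessary and sufficient conditions for
rapid decay for groups acting on finite dimensional CAT(0) cube complexes,
for all finitely generated amalgamated products and HNN extensions, and for
groups equipped with a linear representation.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the combination problem for the rapid decay property:
given a group acting on a space of nonpositive curvature, to decide from the
stabilizers whether the group has rapid decay. We solve the problem for
trees, finite dimensional CAT(0) cube complexes, Euclidean buildings,
symmetric spaces of noncompact type, and all other complete CAT(0) spaces of
finite Nagata dimension. In each case the obvious necessary condition turns
out to be sufficient.

A group has rapid decay if the operator norm of a function supported in a
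ball exceeds its $\ell^2$-norm by a factor at most polynomial in the radius.
The property was discovered by Haagerup \cite{Ha} for free groups and studied
in general by Jolissaint \cite{Jo}, and it is an ingredient in Lafforgue's
work \cite{La2} on the Baum--Connes conjecture. We refer to \cite{Ch} for a
survey.

Combination theorems go back to \cite{Jo}, where free products and certain
special amalgams are treated. Later results cover relatively hyperbolic
groups (Dru\c tu and Sapir \cite{DS}), graph products (Ciobanu, Holt and Rees
\cite{CHR}) and extensions (Garncarek \cite{Ga}). Sapir \cite{Sa} formulated
a relative centroid property that unifies several such arguments, and
Chatterji and Gautero \cite{CG} gave a sufficient condition for graphs of
groups in terms of distortion.

Actions with finite stabilizers have been studied by Chatterji and Ruane
\cite{CR} for cube complexes, and by Ramagge, Robertson and Steger \cite{RRS}
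and Lafforgue \cite{La1} in type $A_2$. The work closest to ours in its
geometric hypotheses is the preprint \cite{Pre}, which studies decay rates
and proves the Baum--Connes conjecture for groups acting properly and
cocompactly on CAT(0) spaces of finite asymptotic Assouad--Nagata dimension.

Our main result is Theorem \ref{main}. Let a finitely generated group $\G$
act by isometries on a complete CAT(0) space $X$ of finite Nagata dimension,
and let $\eps>0$. Then $\G$ has rapid decay if and only if the sets
$\{g : d(x,gx)\le\eps\}$ have rapid decay for the word length of $\G$,
uniformly in $x\in X$. The theorem contains the cases where these sets are
finite or virtually nilpotent, including cocompact lattices, but we claim no
priority for those cases. Our subject is arbitrary stabilizers, which need
not be amenable or even exact.

The proof replaces a function supported on elements that move a point by at
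most $s$ with one supported on elements that move another point by a small
fraction of $s$. The difficulty for a nonproper action is that $X$ gives no
control over the word length of the new elements. We obtain this control
from the stabilizers, in two stages. Lemma \ref{moment} leads to a bound of
the form $\exp(C\sqrt s\log t)$, where $t$ is the word length, and we then
feed this bound back into the argument to make it polynomial.

The later sections deal with particular classes of actions. Cube complexes
are treated in Theorem \ref{cube}. For trees the uniformity is automatic,
and Theorem \ref{tree} states that a finitely generated amalgam or HNN
extension has rapid decay exactly when its vertex groups do, for the induced
length. This reduces the open case of Artin groups \cite{Ch} to those with no
infinite label. Theorem \ref{linear} applies to any finitely generated group
with a linear representation, faithful or not. Some problems that remain
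open are listed at the end.

\section{Preliminaries}

This section fixes notation and collects the standard facts that we need.
Throughout, $\G$ is a group with a length function $\ell:\G\to[0,\infty)$, so
that $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gg')\le\ell(g)+\ell(g')$.
We write $B(t)=\{g:\ell(g)\le t\}$ and $B(\infty)=\G$, and we assume that
there is a constant $h$ with
\[
|B(t)|\le e^{ht}\qquad(t\ge1).
\]
This holds for the word length of a finitely generated group, and for its
restriction to any subgroup.

\subsection{Rapid decay}

Let $\lambda$ be the left regular representation of $\G$.

\begin{definition}
For a finite subset $E$ of $\G$, let $N(E)$ be the maximum of
$\|\lambda(u)\|$ over all functions $u$ supported in $E$ with
$\|u\|_2\le1$. A family $\mathcal E$ of subsets of $\G$ has
\emph{uniform rapid decay} if there exists $\beta\ge0$ such that
\[
N(E\cap B(t))\le t^\beta\qquad(E\in\mathcal E,\ t\ge2).
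\]
A single subset $E$ has \emph{rapid decay} if the family $\{E\}$ has uniform
rapid decay.
\end{definition}

For $E=\G$ this is the usual definition. For a subgroup $E$, it is rapid
decay for the induced length. If $\G$ has rapid decay, then every family of
subsets of $\G$ has uniform rapid decay.

A function $f$ on $\G$ is \emph{symmetric} if $f(g^{-1})=f(g)$ for all $g$.
We call it a \emph{weight} if it is finitely supported, symmetric and
nonnegative, with $\|f\|_2=1$.

\begin{lemma}\label{basic}
Let $E$ and $E'$ be nonempty finite subsets of $\G$.
\begin{enumerate}
\item[(i)] We have $1\le N(E)\le|E|^{1/2}$, with equality on the right if $E$
lies in an amenable subgroup.
\item[(ii)] We have $N(E)\le N(E\cup E')\le N(E)+N(E')$, and $N(aEb)=N(E)$
for $a,b\in\G$. The value of $N(E)$ may be computed in any subgroup
containing $E$.
\item[(iii)] If $E=E^{-1}$, some weight $f$ supported in $E$ satisfies
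$N(E)\le2\|\lambda(f)\|$.
\item[(iv)] If $\xi\in\ell^2(\G)$ is a unit vector, then
$\sum_{z\in E}|\langle\lambda(z)\xi,\xi\rangle|^2\le N(E)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|u\|_2\le\|\lambda(u)\|\le\|u\|_1$, with equality on the right for
nonnegative $u$ on an amenable group, and this gives (i). Part (ii) holds
because each $\lambda(a)$ is unitary and $\lambda$ restricts on a subgroup to
a multiple of its regular representation. For (iii), take $u$ attaining
$N(E)$ and normalize the function $g\mapsto|u(g)|+|u(g^{-1})|$. Part (iv) is
dual to the inequality $|\langle\lambda(u)\xi,\xi\rangle|\le N(E)\|u\|_2$ for
$u$ supported in $E$.
\end{proof}

\subsection{Nonnegative kernels}

We regard bounded operators on $\ell^2(\G)$ as matrices, or kernels, indexed
by $\G$. For nonnegative kernels we write $K\preceq K'$ if
$K(a,b)\le K'(a,b)$ for all $a$ and $b$. This relation is preserved by sums
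and products, and it implies $\|K\|\le\|K'\|$. If $K$ is symmetric and
nonnegative, then $\|K^k\|=\|K\|^k$, and $\|K\|$ is the supremum of
$\langle K\xi,\xi\rangle$ over finitely supported unit vectors $\xi\ge0$.

A finitely supported function $u$ gives a kernel $T_u(a,b)=u(a^{-1}b)$. We
have $T_uT_{u'}=T_{u*u'}$ and $\|T_u\|=\|\lambda(u)\|$.

\begin{definition}
For $0\le L\le\infty$, let $P_L$ be the orthogonal projection onto
$\ell^2(B(L))$. Given a weight $f$, we write
\[
T=T_f,\qquad \rho_L=\|P_LTP_L\|,\qquad \rho=\rho_\infty=\|\lambda(f)\|.
\]
\end{definition}

Note that $\rho_L$ is nondecreasing in $L$.

\begin{lemma}\label{powers}
Let $f$ be a weight supported in $B(t)$, let $k\ge1$ and let $L\ge kt$. Then
$\rho_L\ge1$ and $\|f^{*k}\|_2\le\rho_L^{k-1}$.
\end{lemma}

\begin{proof}
For $0\le j\le k$, the vector $T^j\delta_1=f^{*j}$ is supported in $B(L)$.
Therefore $f=P_LTP_L\delta_1$ and $f^{*k}=(P_LTP_L)^{k-1}f$.
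\end{proof}

\subsection{CAT(0) spaces of finite Nagata dimension}

A nonempty finite subset $Y$ of a complete CAT(0) space lies in a unique
closed ball of least radius \cite[II.2.7]{BH}. We denote its centre by $c(Y)$
and its radius by $\rad(Y)$.

\begin{lemma}\label{centres}
If $Y\subseteq Z$, then
$d(c(Y),c(Z))^2\le2\bigl(\rad(Z)^2-\rad(Y)^2\bigr)$.
\end{lemma}

\begin{proof}
Let $p$ be the midpoint of $c(Y)$ and $c(Z)$. For $y\in Y$, the CAT(0)
inequality gives
\[
d(p,y)^2\le\tfrac12\rad(Y)^2+\tfrac12\rad(Z)^2-\tfrac14d(c(Y),c(Z))^2.
\]
For some $y\in Y$, the left hand side is at least $\rad(Y)^2$.
\end{proof}

\begin{definition}\label{nagata}
A metric space $X$ has \emph{finite Nagata dimension} if there are constants
$m,D\ge1$ with the following property. For every $s>0$ there are $m$ families
of subsets of $X$, each consisting of pairwise disjoint sets of diameter at
most $Ds$, such that every closed ball of radius $s$ lies in a member of one
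of the families. We call these the \emph{families at scale $s$}.
\end{definition}

\begin{remark}\label{LS}
This agrees with the definition of Lang and Schlichenmaier: one passes from
the coloured covers of \cite[Proposition 2.5]{LS} to the families above by
taking neighbourhoods. It is proved in \cite{LS} that Euclidean buildings and
homogeneous Hadamard manifolds have finite Nagata dimension, and that the
property is preserved by finite products. The buildings need not be locally
finite.
\end{remark}

\section{Markings}

We now let $\G$ act by isometries on a metric space $X$, and compare
convolution operators with operators attached to small subsets of $X$. No
assumption on $X$ is needed until \S\ref{paths}.

\subsection{Definitions}

\begin{definition}
For $x\in X$ and $s\ge0$, the \emph{$s$-stabilizer} of $x$ is the symmetric
set $\G_x(s)=\{g\in\G:d(x,gx)\le s\}$. For finite $t$ we put
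\[
N(s,t)=\max_{x\in X}N(\G_x(s)\cap B(t)),\qquad \Delta(s,t)=\log N(s,t).
\]
A weight is of \emph{type $(s,t)$} if it is supported in $\G_x(s)\cap B(t)$
for some $x$.
\end{definition}

The maximum exists because $B(t)$ is finite. The function $\Delta$ is
nonnegative and nondecreasing in each variable. By Lemma \ref{basic} (iii),
there is always a weight of type $(s,t)$ with
\begin{equation}\label{extremal}
\Delta(s,t)\le\log\rho+\log2.
\end{equation}

\begin{definition}
A \emph{marking} is a finitely supported function
$\phi:\G\times X\to[0,\infty)$ such that $\phi(g^{-1},g^{-1}y)=\phi(g,y)$.
Its \emph{marks} are the points $y$ with $\phi(g,y)\ne0$ for some $g$. We put
$\bar\phi(g)=\sum_y\phi(g,y)$, and for $V\subseteq X$ we define the kernel
\[
F_V(a,b)=\sum_{y\,:\,ay\in V}\phi(a^{-1}b,y).
\]
\end{definition}

The kernel $F_V$ is symmetric and nonnegative. If $\mathcal V$ is a family of
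disjoint sets, then $\sum_{V\in\mathcal V}F_V\preceq T_{\bar\phi}$.

\subsection{Two norm estimates}

The first estimate is a form of the Cauchy--Schwarz argument at the centre of
a triangle that underlies \cite{Ha,CR,Sa}.

\begin{lemma}\label{local}
Let $\phi$ be a marking, let $V$ have diameter at most $s/2$, and let
$L<\infty$. Then
\[
\|P_LF_VP_L\|\le N(s,2L)\,\|\bar\phi\|_2.
\]
\end{lemma}

\begin{proof}
We may assume that $V$ contains a point $v$. Put $E=\G_v(s)\cap B(2L)$, and
let $\xi\ge0$ be a unit vector supported in $B(L)$. Then
\[
\langle F_V\xi,\xi\rangle=\sum_{g,y}\phi(g,y)\Phi(g,y),
\qquad\text{where}\quad
\Phi(g,y)=\sum_{a\,:\,ay\in V}\xi(a)\xi(ag).
\]
Suppose that $a,a'\in B(L)$ and $ay,a'y\in V$, and let $z=a'a^{-1}$. Since
\[
d(v,zv)\le d(v,a'y)+d(zay,zv)\le s,
\]
we have $z\in E$. Hence $\Phi(g,y)^2$ is at most
\[
\Psi(g)=\sum_{z\in E}\ \sum_{a\in\G}\xi(a)\xi(za)\,\xi(ag)\xi(zag),
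\]
which does not depend on $y$. Summing first over $g$ and then over $a$, and
using Lemma \ref{basic} (iv), we find that
\[
\sum_g\Psi(g)=\sum_{z\in E}\langle\lambda(z)\xi,\xi\rangle^2\le N(E)^2.
\]
Therefore
$\langle F_V\xi,\xi\rangle\le\sum_g\bar\phi(g)\Psi(g)^{1/2}
\le N(E)\|\bar\phi\|_2$.
\end{proof}

The second estimate involves no truncation. It will enable us to choose $L$.

\begin{lemma}\label{moment}
Let $\phi$ be a marking with set of marks $Y$, and suppose that $\bar\phi$ is
supported in $B(t)$. If $V$ has diameter at most $s$ and $k\ge2$ is even,
then
\[
\|F_V\|^k\le|Y|\,N(s,kt)\,\|\bar\phi^{*k}\|_2.
\]
\end{lemma}

\begin{proof}
For $y\in Y$, let $R_y$ be the projection onto the functions supported in
$\{a:ay\in V\}$, and put $G=F_V^{k/2}$. Every function in the range of $G$ is
supported in the union of these sets, so
$\|G\xi\|^2\le\sum_y\|R_yG\xi\|^2$ for all $\xi$. This gives
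\[
\|F_V\|^k=\|G\|^2\le\sum_{y\in Y}\|R_yG\|^2=\sum_{y\in Y}\|R_yF_V^kR_y\|.
\]
If $ay$ and $by$ both lie in $V$, then $a^{-1}b\in\G_y(s)$. Thus
$R_yF_V^kR_y\preceq T_u$, where $u$ is the restriction of $\bar\phi^{*k}$ to
$\G_y(s)$. As $u$ is supported in $\G_y(s)\cap B(kt)$, we have
$\|T_u\|\le N(s,kt)\|\bar\phi^{*k}\|_2$.
\end{proof}

\subsection{Centres of paths}\label{paths}

From here to the end of \S\ref{mainsection}, $X$ is a complete CAT(0) space
of finite Nagata dimension. The next result finds a marking for which one of
the operators $F_V$ accounts for a definite fraction of the norm. The use of
covers to localize operator norms is familiar from \cite{CTWY}.

\begin{proposition}\label{key}
Let $0<\theta<1$. There exist an integer $n\ge1$ and a constant $C\ge1$,
depending only on $X$ and $\theta$, with the following property. Let $f$ be
a weight of type $(s,t)$, where $s>0$ and $t\ge1$, and let
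$t\le L\le\infty$. Then there exist an integer $1\le j\le n$, a marking
$\phi$ with $\bar\phi=f^{*j}$ and at most $e^{hjt}$ marks, and a set $V$ of
diameter at most $\theta s/2$, such that
\[
\|P_LF_VP_L\|\ge C^{-1}(\rho_L/\rho)^n\rho^j.
\]
\end{proposition}

\begin{proof}
Let $m$ and $D$ be as in Definition \ref{nagata}, and put
\[
\eta=\theta/(2D),\qquad J=\lceil2D^2/\eta^2\rceil,\qquad n=3^J.
\]
Choose $x$ so that $f$ is supported in $\G_x(s)\cap B(t)$. A \emph{path} of
length $j$ is a sequence $(a_0,\dots,a_j)$ in $\G$ whose \emph{mass}
$\prod_if(a_{i-1}^{-1}a_i)$ is positive. Its centre and radius are those of
the set $\{a_0x,\dots,a_jx\}$. The entry $T^j(a,b)$ is the total mass of the
paths of length $j$ from $a$ to $b$.

Let $\phi_j(g,y)$ be the total mass of the paths of length $j$ from $1$ to
$g$ with centre $y$. Centres commute with left translation, and reversing a
path changes neither its mass nor its centre. It follows that $\phi_j$ is a
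marking. It satisfies $\bar\phi_j=f^{*j}$ and has at most $|B(t)|^j$ marks.
We write $F_{j,V}$ for the associated kernels, so that $F_{j,V}(a,b)$ is the
total mass of the paths of length $j$ from $a$ to $b$ with centre in $V$.
Let $M_j$ be the supremum of $\|P_LF_{j,V}P_L\|$ over the sets $V$ of
diameter at most $\theta s/2$.

Call a path of length $3j$ \emph{stable} if each of its three consecutive
thirds has centre within $\eta s$ of the centre of the whole path. Let
$G_j(a,b)$ be the total mass of the stable paths of length $3j$ from $a$ to
$b$ that lie in $B(L)$. We first show that
\begin{equation}\label{stable}
\|G_j\|\le mM_j\rho^{2j}.
\end{equation}
Let $\mathcal V_1,\dots,\mathcal V_m$ be the families at scale $\eta s$;
their members have diameter at most $\theta s/2$. The centres of the three
thirds of a stable path lie in a common member $V$ of one of these families.
Writing $H_V=P_LF_{j,V}P_L$, we obtain
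\[
G_j\preceq\sum_{i=1}^m\ \sum_{V\in\mathcal V_i}H_V^3.
\]
For fixed $i$ we have $\sum_{V\in\mathcal V_i}H_V\preceq T^j$, and hence
$\sum_{V\in\mathcal V_i}H_V^2\preceq T^{2j}$. For a unit vector $\xi\ge0$,
this gives
\[
\sum_{V\in\mathcal V_i}\langle H_V^3\xi,\xi\rangle
\le M_j\sum_{V\in\mathcal V_i}\|H_V\xi\|^2
\le M_j\langle T^{2j}\xi,\xi\rangle\le M_j\rho^{2j},
\]
which proves \eqref{stable}.

Now let $\mathcal U_1,\dots,\mathcal U_m$ be the families at scale $s$. For a
member $U$ of one of them, let $T_U$ be the compression of $T$ to
$\{a\in B(L):ax\in U\}$. Since $T(a,b)\ne0$ implies $d(ax,bx)\le s$, we have
$P_LTP_L\preceq\sum_i\sum_{U\in\mathcal U_i}T_U$. Each inner sum is block
diagonal, so
\begin{equation}\label{confine}
\rho_L\le m\sup_U\|T_U\|.
\end{equation}

A path contributing to $T_U^n$ lies in $B(L)$ and has radius at most $Ds$.
Divide it into thirds repeatedly. This produces $(n-1)/2$ subpaths of length
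at least $3$, counting the path itself, and we claim that one of them is
stable. By Lemma \ref{centres}, an unstable path has a third whose squared
radius is smaller by more than $\eta^2s^2/2$. If none of the subpaths were
stable, we could pass to such a third $J$ times in succession. This would
reduce the squared radius by more than $D^2s^2$, which is impossible.

It follows that
\[
T_U^n\preceq\sum_{(i,j)}T^i\,G_j\,T^{n-i-3j},
\]
where the sum runs over the initial positions $i$ and lengths $3j$ of these
subpaths. Combining this with \eqref{stable} and \eqref{confine}, we find that
\[
(\rho_L/m)^n\le nm\,\rho^n\max_{1\le j\le n}M_j\rho^{-j}.
\]
The proposition therefore holds with $C=2nm^{n+1}$.
\end{proof}

\begin{corollary}\label{contract}
In the situation of Proposition \ref{key}, if $L<\infty$ then
\[
\log\rho\le\Delta(\theta s,2L)+n\log(\rho/\rho_L)+\log C.
\]
\end{corollary}

\begin{proof}
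Lemmas \ref{local} and \ref{powers} give
$\|P_LF_VP_L\|\le N(\theta s,2L)\rho^{j-1}$. Compare this with the lower
bound in Proposition \ref{key}.
\end{proof}

\section{Rapid decay and stabilizers}\label{mainsection}

To use Corollary \ref{contract}, we must bound $\rho/\rho_L$ for a value of
$L$ that is not too large. We do this twice. In \S\ref{first}, $L$ is of
order $t^2$ and the bound comes from elements of smaller displacement. In
\S\ref{second}, $L$ is of order $t$ and the bound comes from elements of
larger displacement, which the first estimate keeps under control.

\subsection{A preliminary bound}\label{first}

\begin{lemma}\label{rec1}
Let $0<\theta<1$. There are constants $t_0\ge2$ and $C_1\ge0$ such that
\[
\Delta(s,t)\le2\Delta(\theta s,t^3)+C_1\qquad(s>0,\ t\ge t_0).
\]
\end{lemma}

\begin{proof}
Let $n$ and $C$ be as in Proposition \ref{key}, and put $t_0=4n$. Take a
weight $f$ of type $(s,t)$ satisfying \eqref{extremal}. Proposition
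\ref{key}, applied with $L=\infty$, provides $j$, $\phi$ and $V$ with
$\|F_V\|\ge\rho^j/C$.

Choose an even integer $k$ with $t\le k\le2t$, and now put $L=2nt^2$, so that
$L\ge jkt$. Lemmas \ref{moment} and \ref{powers} show that
\[
(\rho^j/C)^k\le e^{hjt}\,N(\theta s,L)\,\|f^{*jk}\|_2
\le e^{hjt}\,N(\theta s,L)\,\rho_L^{jk}.
\]
Taking logarithms and dividing by $jk$, we obtain
\[
\log(\rho/\rho_L)\le\log C+h+\Delta(\theta s,L)/t.
\]
Corollary \ref{contract} and \eqref{extremal} then give
\[
\Delta(s,t)\le(1+n/t)\,\Delta(\theta s,2L)+(n+1)\log C+nh+\log2.
\]
Since $t\ge4n$, we have $1+n/t\le2$ and $2L\le t^3$.
\end{proof}

\begin{proposition}\label{apriori}
Let $\eps>0$, and suppose that $N(\eps,t)\le t^\beta$ for all $t\ge2$. Then
there is a constant $C_2$ such that
\[
\Delta(s,t)\le C_2\sqrt s\,\log t\qquad(s\ge\eps,\ t\ge2).
\]
\end{proposition}

\begin{proof}
We apply Lemma \ref{rec1} with $\theta=1/36$. By monotonicity it is enough to
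treat $t\ge t_0$. Let $i\ge0$ be the least integer with $36^{-i}s\le\eps$, so
that $6^i\le6\sqrt{s/\eps}$. Applying the lemma $i$ times gives
\[
\Delta(s,t)+C_1\le2^i\bigl(\Delta(\eps,t^{3^i})+C_1\bigr)
\le6^i(\beta\log t+C_1).
\qedhere
\]
\end{proof}

\subsection{The polynomial bound}\label{second}

\begin{lemma}\label{rec2}
There exist an integer $k\ge2$ and constants $0<p<1$ and $C_3\ge0$ such that
\begin{equation}\label{drift}
\tfrac12(1-p)+p\sqrt k\le\tfrac34
\end{equation}
and, for all $s>0$ and $t\ge1$,
\[
\Delta(s,t)\le(1-p)\,\Delta(s/4,2kt)+p\,\Delta(ks,2kt)+C_3.
\]
\end{lemma}

\begin{proof}
Let $n$ and $C$ be given by Proposition \ref{key} for $\theta=1/4$. Put
$k=16n^2$ and $p=n/(n+k-1)$. Then $p\sqrt k\le n/\sqrt k=1/4$, which gives
\eqref{drift}.

Take a weight $f$ of type $(s,t)$ satisfying \eqref{extremal}. The function
$f^{*k}$ is supported in $\G_x(ks)\cap B(kt)$ for some $x$, so Lemma
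\ref{powers} yields
\[
\rho^k=\|\lambda(f^{*k})\|\le N(ks,kt)\,\rho_{kt}^{k-1}.
\]
In other words, $(k-1)\log(\rho/\rho_{kt})\le\Delta(ks,kt)-\log\rho$.
Substituting this into Corollary \ref{contract} with $L=kt$ gives
\[
\Bigl(1+\frac n{k-1}\Bigr)\log\rho
\le\Delta(s/4,2kt)+\frac n{k-1}\,\Delta(ks,kt)+\log C.
\]
Dividing by $1+n/(k-1)$ and using \eqref{extremal}, we obtain the result
with $C_3=\log(2C)$.
\end{proof}

These two estimates combine to give our main result.

\begin{theorem}\label{main}
Let $\G$ act by isometries on a complete CAT(0) space $X$ of finite Nagata
dimension, and let $\eps>0$.
\begin{enumerate}
\item[(i)] If $N(\eps,t)\le t^\beta$ for all $t\ge2$, then there exists
$\alpha\ge0$ such that
\[
N(s,t)\le(4s/\eps)^\alpha\,t^\beta\qquad(s\ge\eps,\ t\ge2).
\]
\item[(ii)] Suppose that $\G$ is finitely generated and that $\ell$ is a word
length. Then $\G$ has rapid decay if and only if the family
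$\{\G_x(\eps):x\in X\}$ has uniform rapid decay.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k$, $p$ and $C_3$ be as in Lemma \ref{rec2}. By \eqref{drift} and the
concavity of the logarithm,
\[
(1-p)\log\tfrac14+p\log k\le2\log\tfrac34<0.
\]
We may therefore choose $\alpha\ge0$ so that
\begin{equation}\label{alpha}
\alpha\bigl((1-p)\log\tfrac14+p\log k\bigr)+\beta\log(2k)+C_3\le0.
\end{equation}
For $s\ge\eps/4$ and $t\ge2$, define
\[
\Theta(s,t)=\max\{0,\ \Delta(s,t)-\beta\log t-\alpha\log(4s/\eps)\}.
\]
By hypothesis, $\Theta(s,t)=0$ for $s\le\eps$. For $s>\eps$, Lemma \ref{rec2}
and \eqref{alpha} give
\[
\Theta(s,t)\le(1-p)\,\Theta(s/4,2kt)+p\,\Theta(ks,2kt).
\]
Put $\mu(t)=\sup_s\Theta(s,t)/\sqrt s$. Proposition \ref{apriori} shows that
$\mu(t)\le C_2\log t$, and the last display together with \eqref{drift} shows
that $\mu(t)\le\frac34\mu(2kt)$. Hence, for every $i\ge0$,
\[
\mu(t)\le(3/4)^i\,C_2\bigl(\log t+i\log(2k)\bigr).
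\]
Letting $i$ tend to infinity gives $\mu(t)=0$, which proves (i).

In (ii), the condition is clearly necessary. Conversely, fix $o\in X$. There
exists $c\ge\eps$ with $d(o,go)\le c\,\ell(g)$ for all $g$, so that
$N(B(t))=N(ct,t)$, and (i) applies.
\end{proof}

\begin{remark}
The $\eps$-stabilizers cannot in general be replaced by the stabilizers. A
torsion free subgroup of finite index in $SL_3(\Z)$ acts freely on the
associated symmetric space, but it contains a solvable subgroup of
exponential growth and so fails to have rapid decay.

For a proper cocompact action, the $\eps$-stabilizers have bounded
cardinality and the condition in (ii) holds trivially. This is the situation
of Valette's conjecture \cite[Conjecture 1]{Ch}.
\end{remark}

\subsection{Polyhedral complexes}

For cellular actions, the genuine stabilizers suffice.

\begin{corollary}\label{cells}
Let $X$ be a piecewise Euclidean CAT(0) complex with finitely many shapes of
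cells and finite Nagata dimension, for example a polysimplicial Euclidean
building. A finitely generated group acting on $X$ by cellular isometries has
rapid decay if and only if the family of its cell stabilizers has uniform
rapid decay.
\end{corollary}

\begin{proof}
The space $X$ is complete \cite[I.7]{BH}. For a cell $\sigma$, let
$O_\sigma$ be the open star of its barycentre in the barycentric subdivision.
The barycentric coordinates of this subdivision are uniformly Lipschitz, and
at each point one of them is at least $1/(1+\dim X)$. Hence there exists
$\eps>0$ such that, for every $x$, the closed $\eps$-ball about $x$ lies in
some $O_\sigma$. If $g\in\G_x(\eps)$, then $gx\in O_\sigma\cap O_{g\sigma}$.
The stars of distinct cells of equal dimension are disjoint, so
$g\sigma=\sigma$. Thus every $\eps$-stabilizer lies in a cell stabilizer,
and Theorem \ref{main} applies.
\end{proof}

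\section{Cube complexes and graphs of groups}

In a cube complex, medians can take the place of centres of paths, as they do
in \cite{CR}. The estimates of \S2.2 then apply without any use of covers.

\subsection{Cube complexes}

Let $X$ be the vertex set of a CAT(0) cube complex of finite dimension
$\kappa$, with the metric of the $1$-skeleton. The interval $I(x,y)$ is the
set of vertices lying on a geodesic from $x$ to $y$. Any three vertices have
a median, which lies in the interval between each two of them.

\begin{lemma}\label{interval}
At most $(1+s)^\kappa$ vertices of $I(x,y)$ lie within distance $s$ of $x$.
\end{lemma}

\begin{proof}
We recall the argument from \cite{BCGNW}. The half-spaces containing $y$ but
not $x$ are partially ordered by inclusion, and incomparable ones have
crossing hyperplanes. At most $\kappa$ hyperplanes can cross pairwise, so by
Dilworth's theorem these half-spaces can be partitioned into at most $\kappa$
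chains. A vertex of $I(x,y)$ is determined by the number of members of each
chain that contain it, and these numbers add up to its distance from $x$.
\end{proof}

\begin{theorem}\label{cube}
A finitely generated group acting by automorphisms on a finite dimensional
CAT(0) cube complex has rapid decay if and only if the family of its vertex
stabilizers has uniform rapid decay.
\end{theorem}

\begin{proof}
Only sufficiency needs proof, and the hypothesis says that $N(0,t)$ is
bounded by a power of $t$. Fix a vertex $o$ and a constant $c$ with
$d(o,go)\le c\,\ell(g)$ for all $g$. Let $f$ be a weight supported in $B(t)$,
where $t\ge2$, and put $s=ct$ and $q=(1+s)^\kappa$.

Define $\phi(g,y)$ to be $f(g)$ if $y\in I(o,go)$, and $0$ otherwise. This is
a marking. By Lemma \ref{interval} it satisfies $\bar\phi\le qf$ and has at
most $qe^{ht}$ marks. For a vertex $v$, write $F_v=F_{\{v\}}$; the entry
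$F_v(a,b)$ equals $T(a,b)$ if $v\in I(ao,bo)$, and $0$ otherwise. We claim
that
\begin{equation}\label{median}
\rho_L\le q\sup_v\|P_LF_vP_L\|\qquad(L\le\infty).
\end{equation}

Let $M(a)$ be the set of vertices of $I(ao,o)$ within distance $s$ of $ao$,
so that $|M(a)|\le q$. If $T(a,b)\ne0$, the median $v$ of $o$, $ao$ and $bo$
lies in $M(a)\cap M(b)$ and satisfies $F_v(a,b)=T(a,b)$. Given a unit vector
$\xi\ge0$ supported in $B(L)$, let $\xi_v$ be its restriction to
$\{a:v\in M(a)\}$. Then
\[
\langle T\xi,\xi\rangle\le\sum_v\langle F_v\xi_v,\xi_v\rangle
\qquad\text{and}\qquad\sum_v\|\xi_v\|^2\le q,
\]
which proves \eqref{median}.

Choose an even integer $k$ with $t\le k\le2t$. The case $L=\infty$ of
\eqref{median}, together with Lemmas \ref{moment} and \ref{powers}, gives
\[
(\rho/q)^k\le qe^{ht}\,N(0,2t^2)\,q^k\rho_{2t^2}^k,
\]
and hence $\rho\le e^hq^3N(0,2t^2)\,\rho_{2t^2}$. The case $L=2t^2$, together
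with Lemma \ref{local}, gives $\rho_{2t^2}\le q^2N(0,4t^2)$. By Lemma
\ref{basic} (iii), we conclude that
\[
N(B(t))\le2e^h(1+ct)^{5\kappa}N(0,4t^2)^2.
\qedhere
\]
\end{proof}

\begin{example}
Suppose that a subgroup $H$ with rapid decay is the image of a retraction $r$
of the finitely generated group $\G$. For some constant $c$ and every
$a\in\G$, the map $r$ takes $aHa^{-1}$ isomorphically onto $H$ and takes
$B(t)$ into $B(ct)$. By Lemma \ref{basic} (ii), the conjugates of $H$ have
uniform rapid decay. Thus $\G$ has rapid decay whenever it acts as in
Corollary \ref{cells} or Theorem \ref{cube}, with finitely many orbits of
cells, and the relevant stabilizers are retracts with rapid decay.
\end{example}

\subsection{Graphs of groups}

For trees, no uniformity has to be assumed, and there is no condition on the
edge groups.

\begin{theorem}\label{tree}
Let $\G$ be a finitely generated group acting on a simplicial tree; for
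example, $\G$ may be an amalgamated product or an HNN extension. Then $\G$
has rapid decay if and only if each vertex stabilizer has rapid decay for the
word length of $\G$.
\end{theorem}

\begin{proof}
Let $S$ be the finite symmetric generating set defining $\ell$. Fix a vertex
$o$, and let $X_0$ be the finite subtree spanned by $o$ and $So$. If
$g=s_1\cdots s_r$ with $s_i\in S$, the union of the trees
$s_1\cdots s_iX_0$ for $0\le i\le r$ is connected. Therefore
$I(o,go)\subseteq B(t)X_0$ for all $g\in B(t)$.

Let $v$ be any vertex, and put $E=\G_v(0)\cap B(t)$. Among the vertices fixed
by every element of $E$, let $w$ be the nearest to $o$. If $w\ne o$, some
$g\in E$ moves the neighbour of $w$ in the direction of $o$, and then
$w\in I(o,go)$. In all cases, we can write $w=aw_0$ with $a\in B(t)$ and
$w_0\in X_0$. It follows that
\[
a^{-1}Ea\subseteq\G_{w_0}(0)\cap B(3t).
\]
If the finitely many groups $\G_{w_0}(0)$ have rapid decay, Lemma \ref{basic}
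(ii) now shows that the family of all vertex stabilizers has uniform rapid
decay, and Theorem \ref{cube} applies. The converse is clear.
\end{proof}

\begin{corollary}\label{distortion}
Let $\G$ be the fundamental group of a finite graph of groups. If the vertex
groups are finitely generated, have rapid decay for their own word lengths,
and are at most polynomially distorted in $\G$, then $\G$ has rapid decay.
\end{corollary}

\begin{proof}
The intersection of $B(t)$ with a vertex group lies in a ball of that group
whose radius is polynomial in $t$. Apply Theorem \ref{tree} to the
Bass--Serre tree.
\end{proof}

\begin{example}
Let $G$ be a finitely generated group with rapid decay, and let $H$ be any
subgroup of $G$. The double $G*_HG$ and the group
$\langle G,z\mid zg=gz\ (g\in H)\rangle$ both have rapid decay, since their
vertex groups are retracts.
\end{example}

\begin{corollary}\label{artin}
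An Artin group $A_S$ of finite rank has rapid decay if and only if each of
its standard parabolic subgroups with no infinite label has rapid decay.
\end{corollary}

\begin{proof}
Standard parabolic subgroups are Artin groups \cite{vdL}, and they are
undistorted \cite{CP}. If $m_{st}=\infty$, then $A_S$ is the amalgamated
product of $A_{S\setminus\{s\}}$ and $A_{S\setminus\{t\}}$ over
$A_{S\setminus\{s,t\}}$. Sufficiency follows from Corollary
\ref{distortion} by induction on $|S|$, and necessity is clear.
\end{proof}

\section{Groups with a linear representation}

Our last application uses Theorem \ref{main} in higher rank. The method of
making a linear group act on buildings by means of valuations is that of
\cite{AS} and \cite{GHW}.

\subsection{Spaces of norms}

Let $F_v$ be a field that is complete for a valuation $v$ with value group
$\Z$, and put $|\cdot|_v=e^{-v(\cdot)}$. Let $X_v$ be the set of ultrametric
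norms on $F_v^n$. Similarly, let $X_\R$ be the set of Euclidean norms on
$\R^n$. In either case, two norms $\nu,\nu'$ have a common orthogonal basis
$(e_i)$, and the formula
\[
d(\nu,\nu')^2=\sum_i\bigl(\log\nu(e_i)-\log\nu'(e_i)\bigr)^2
\]
defines a complete CAT(0) metric that is invariant under the general linear
group. The space $X_v$ is the product of a line and a Euclidean building
\cite{Pa}, and $X_\R$ is a homogeneous Hadamard manifold \cite[II.10]{BH}.
By Remark \ref{LS}, any finite product of such spaces satisfies the
hypotheses of Theorem \ref{main}.

\begin{lemma}\label{eigen}
If an invertible matrix $g$ moves some point of $X_v$ or $X_\R$ by at most
$s$, then every eigenvalue of $g$ has absolute value at most $e^s$.
\end{lemma}

\begin{proof}
If $d(\nu,g\nu)\le s$, the operator norm of $g$ for $\nu$ is at most $e^s$.
The entries of $g^j$ therefore have absolute value $O(e^{js})$ as
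$j\to\infty$, and the same is then true of the eigenvalues of $g^j$.
\end{proof}

\subsection{Unipotent preimages}

\begin{definition}
Let $\pi:\G\to GL_n(K)$ be a homomorphism, where $K$ is a field. A subgroup
$H$ of $\G$ is \emph{$\pi$-unipotent} if every element of $\pi(H)$ is
unipotent.
\end{definition}

\begin{theorem}\label{linear}
Let $\G$ be a finitely generated group, and let $\pi:\G\to GL_n(K)$ be any
homomorphism. Then $\G$ has rapid decay if and only if the family of its
$\pi$-unipotent subgroups has uniform rapid decay for the word length of
$\G$.
\end{theorem}

\begin{proof}
Only sufficiency needs proof. We may take $K$ to be finitely generated and,
after adjoining an indeterminate, transcendental over its prime field. Then
$K$ is a finite extension of the fraction field $F$ of a polynomial ring
$R=\Lambda[z_1,\dots,z_r]$, where $r\ge1$ and $\Lambda$ is $\Z$ or
$\mathbb F_p$. Restriction of scalars does not affect unipotence, so we may
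assume that $K=F$. Then $\pi(\G)\subseteq GL_n(R[1/Q])$ for some nonzero
$Q\in R$.

Let $\Sigma$ consist of the valuations of $F$ attached to the irreducible
factors of $Q$ in $R$, together with $-\deg$, where $\deg$ is the total
degree. An element of $R[1/Q]$ on which every $v\in\Sigma$ is nonnegative
lies in $\Lambda$. Let $\G$ act on the product $X$ of the spaces $X_v$ for
$v\in\Sigma$. In characteristic zero we include a further factor $X_\R$, on
which $\G$ acts by evaluation at an integer point where $Q$ does not vanish.

Put $\eps=1/(2n^3)$, let $x\in X$ and $t\ge2$, and let
$E=\G_x(\eps)\cap B(t)$. This set is symmetric and contains $1$. If
$g\in E^{n^2}$, then $g$ moves each coordinate of $x$ by at most $1/(2n)$. By
Lemma \ref{eigen}, each coefficient $\gamma$ of the characteristic polynomial
of $\pi(g)$ satisfies $v(\gamma)\ge-1/2$, and hence $v(\gamma)\ge0$, for all
$v\in\Sigma$. Thus $\gamma\in\Lambda$. In characteristic zero, the real
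factor also gives $|\gamma|\le2^ne^{1/2}$. The eigenvalues of $\pi(g)$
therefore lie in a finite subset $Z$ of the algebraic closure $\overline F$
that does not depend on $x$ or $t$.

We finish with Burnside's trace argument. Let $W_1,\dots,W_l$ be the
composition factors of $\overline F{}^n$ as a module for $\langle E\rangle$,
and let $H$ be the kernel of the action of $\langle E\rangle$ on their direct
sum. This subgroup is $\pi$-unipotent. The span of the image of $E^j$ in
$\operatorname{End}(W_i)$ increases strictly with $j$ until it is an algebra,
and by Burnside's theorem that algebra is $\operatorname{End}(W_i)$. So
$\operatorname{End}(W_i)$ has a basis consisting of images of elements
$b\in E^{n^2-1}$.

Since the trace form on $\operatorname{End}(W_i)$ is nondegenerate, the coset
$gH$ of an element $g\in E$ is determined by the traces of the elements $gb$
on the $W_i$. There are at most $n^2$ such traces, and each is a sum of
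$\dim W_i$ elements of $Z$. Hence $E$ meets at most $|Z|^{n^3}$ cosets $gH$.
For $g\in E$ we have $E\cap gH\subseteq g(H\cap B(2t))$, so Lemma
\ref{basic} (ii) gives
\[
N(E)\le|Z|^{n^3}N(H\cap B(2t)).
\]
The $\eps$-stabilizers therefore have uniform rapid decay, and Theorem
\ref{main} completes the proof.
\end{proof}

\begin{remark}
Unlike the extension theorem of \cite{Ga}, Theorem \ref{linear} does not
require the quotient $\pi(\G)$ to have rapid decay. If $\pi$ is faithful, the
$\pi$-unipotent subgroups are nilpotent, and by Lemma \ref{basic} (i) the
condition becomes a uniform polynomial bound on $|H\cap B(t)|$.
\end{remark}

\section{Concluding remarks}

Some hypothesis on dimension is needed in these results. Thompson's group
$F$ acts freely on an infinite dimensional CAT(0) cube complex \cite{Fa}, but
it contains $\Z\wr\Z$ and so does not have rapid decay. We do not know
whether the hypothesis on Nagata dimension can be removed from Corollary
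\ref{cells}, and our arguments do not decide whether every group acting
properly and cocompactly on a CAT(0) space has rapid decay.

Theorem \ref{tree} shows that for trees it is enough to test the stabilizers
one at a time. We do not know whether the same holds for a cocompact action
on a cube complex of higher dimension, where an interval may contain vertices
far from any short path in the Cayley graph.

Corollary \ref{artin} leaves open the Artin groups with no infinite label.
Corollary \ref{cells} would apply to their Deligne complexes, if these were
known to be CAT(0) and of finite Nagata dimension.

\end{document}
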